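\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\Xhat}{\hat{X}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
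\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\title{Iterated algebraic $K$-theory and the telescope conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every commutative ring spectrum $R$ and every $h\geq 3$, we prove that the $T(h)$-localization of $K(K(R))$ is either zero or not $K(h)$-local. In particular, the iterated algebraic $K$-theory of $ku$ violates the telescope conjecture from the second iterate onward. The proof rests on an open image theorem for the monodromy of algebraic $K$-theory in the Morava stabilizer group.
\end{abstract}

\tableofcontents
\vspace{1cm}

Write $\ka_n=K^{(n-1)}(ku)$ for the $(n-1)$-fold algebraic $K$-theory of connective complex $K$-theory. Lind, Sati and Westerland \cite{LSW} twisted these theories by higher gerbes. They were motivated by the redshift conjectures of Ausoni and Rognes \cite{AR02,AR08}, and hoped that $\ka_n$ would turn out to be a geometric relative of Morava $E$-theory of height $n$. It is now known that $\ka_n$ has height exactly $n$ \cite{CMNN,LMMT,Yuan,BSY}.

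\medskip
The next question is whether Morava $E$-theory accounts for the periodic phenomena in $\ka_n$. The $v_h$-periodic homotopy of a spectrum $X$ is carried by its telescopic localization $L_{T(h)}X$, whereas Morava $E$-theory sees only $L_{K(h)}X$. We say that $X$ \emph{satisfies the telescope conjecture at height $h$} if the two agree. The sphere does not do so for $h\geq2$, by the work of Burklund, Hahn, Levy and Schlank \cite{BHLS}. The first step of the redshift tower is better behaved: the $K$-theory of the Adams summand and the $K$-theory of $ko$ both satisfy the conjecture at height two \cite{HRW,AKAR}. Our main result is that this good behavior never survives a second step, whatever ring one starts from.

\begin{introthm}\label{thmA}
Let $R$ be an $E_\infty$ ring spectrum, $p$ any prime, and $h\geq3$. The following are equivalent:
\begin{enumerate}\itemsep0em
\item $L_{T(h)}K(K(R))$ is $K(h)$-local.
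\item $L_{T(h)}K(K(R))=0$.
\item $L_{T(h-2)}R=0$.
\end{enumerate}
\end{introthm}

We prove this in Sec.~\ref{sec:proofA}. It follows that for $n\geq3$ the spectrum $\ka_n$ violates the telescope conjecture at every height from $2$ to $n$. It also follows that the Lichtenbaum--Quillen property, phrased with the chromatic localization $L_n$, fails for all these spectra (Corollary \ref{cor:an}).

\medskip
The cause of the failure is a symmetry. The $K(1)$-local $K$-theory of a field carries a cyclotomic character with values in the height one stabilizer group $\Z_p^\times$, and this character becomes trivial over the algebraic closure. At greater heights the analogous monodromy cannot be removed by extending the ring. Let $\G_n$ be the Morava stabilizer group, let $E_n(C)$ be the Lubin--Tate theory of a field $C$, and let $E_n(C)^{hg}$ denote the homotopy fixed points of $\Z$ acting through $g\in\G_n$.

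\begin{introthm}\label{thmB}
Let $n\geq2$. There are an algebraically closed field $C$ of characteristic $p$ and an open subgroup $H$ of the group of elements of reduced norm one in $\G_n$ with the following property. For every $g\in H$ and every nonzero compact object $A$ in the category of $T(n-1)$-local $E_\infty$ rings, there is an $E_\infty$ ring map $K(A)\to E_n(C)^{hg}$.
\end{introthm}

This is proved in Sec.~\ref{sec:open}. Every $T(n-1)$-local $E_\infty$ ring is a filtered colimit of compact ones, so the theorem constrains the $K$-theory of all of them. To obtain Theorem \ref{thmA}, we combine it with the statement that $K$-theory converts any monodromy of infinite order into a failure of the telescope conjecture (Theorem \ref{thm:fixed}).

\medskip
The closest earlier result is the main theorem of \cite{BHLS}, which treats the $K$-theory of the fixed points of Adams operations on $BP\langle n\rangle$. It shows that $K(K(\Z))$, for example, fails the conjecture at height two. Adams operations are central in $\G_n$, and the proof in \cite{BHLS} uses cyclotomic redshift \cite{BMCSY} and the finiteness of the homotopy of $BP\langle n\rangle$ modulo $(p,\dots,v_n)$. None of this is available for the elements supplied by Theorem \ref{thmB}. Our proof of Theorem \ref{thm:fixed} is independent of theirs, but we take its central idea from them: compare a nearly trivial action with the trivial one in a finite range, and pass to the telescope by a Lichtenbaum--Quillen bound. The division of that bound into a Segal conjecture and a canonical vanishing statement is due to Hahn and Wilson \cite{HW}. The starting point for Theorem \ref{thmB} is Yuan's trace map out of the $K$-theory of a Tate construction \cite{Yuan}, and we use Lubin--Tate theories of perfect rings in the manner of Burklund, Schlank and Yuan \cite{BSY}.

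\medskip
Sec.~\ref{sec:gen} fixes conventions and lists the results that we quote. The monodromy of $K$-theory is the subject of Sec.~\ref{sec:mono}. In Sec.~\ref{sec:thh} we study the topological Hochschild homology of Lubin--Tate theory twisted by an automorphism. The two are combined in Sec.~\ref{sec:fail}, and Sec.~\ref{sec:q} records two questions that remain open.

\section{Telescopes and redshift}\label{sec:gen}

Throughout, $p$ is a fixed prime, a \emph{commutative ring} is an $E_\infty$ ring spectrum, $\otimes$ is the smash product, and all group actions are Borel. A spectrum is \emph{$b$-truncated} if its homotopy vanishes above degree $b$.

\subsection{Generalities on the telescope conjecture}

Given $h\geq1$, choose a finite $p$-local spectrum $V_0$ of type $h$. Put $V=\End(V_0)$, choose a central $v_h$-element $v\in\pi_*V$ \cite{HS}, and let $T(h)=V[v^{-1}]$. A spectrum $X$ satisfies the telescope conjecture at height $h$ exactly when $T(h)\otimes X$ is $L_h$-local. We use two standard facts.
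\begin{itemize}\itemsep0em
\item[(T1)] $L_h$ is smashing, and $L_h\Sph$ lies in the thick subcategory generated by the spectra $MU\otimes X$ \cite[Ch.~8]{Rav92}.
\item[(T2)] $T(h)\otimes MU\otimes X$ is $L_h$-local for every $X$ \cite{Rav93}.
\end{itemize}

\begin{lem}\label{lem:perm}
Let $X=\colim X_\alpha$ be a filtered colimit of ring spectra. Suppose that each $X_\alpha$ admits a ring map to $X'$; no compatibility is required. If $X$ satisfies the telescope conjecture at height $h$, so does $X'$.
\end{lem}

\begin{proof}
Let $J\to\Sph$ be the fiber of the unit of $MU$. By (T1) and (T2), a ring spectrum $Y$ satisfies the conjecture if and only if $J^{\otimes s}\to\Sph\to T(h)\otimes Y$ is null for some $s$. Choose such an $s$ for $X$. A finite spectrum mapping to $J^{\otimes s}$ then maps trivially to some $T(h)\otimes X_\alpha$, and hence to $T(h)\otimes X'$. So $J^{\otimes s}\to T(h)\otimes X'$ is phantom. The corresponding map out of $J^{\otimes 2s}$ factors through a composite of two phantom maps, and is therefore null \cite{CS}.
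\end{proof}

In particular, the conjecture passes along any ring map $X\to X'$.

\medskip
Let $\T$ be the circle group and $G$ either $\T$ or a subgroup $C_{p^j}$. Write $\lambda$ for the standard character and $a\colon S^0\to S^\lambda$ for its Euler class.

\begin{defn}
A $G$-spectrum $X$ is \emph{$d$-nilpotent} if $a^d\colon X\to S^{d\lambda}\otimes X$ is equivariantly null.
\end{defn}

A ring is $d$-nilpotent as soon as $a^d\cdot1=0$, and then so are its modules. The property passes to retracts and to smash products with any spectrum. An extension of a $d$-nilpotent by a $d'$-nilpotent spectrum is $(d+d')$-nilpotent.

\subsection{Results on $K$-theory and Lubin--Tate theory}

For a perfect $\F_p$-algebra $S$, let $E_n(S)$ be the Lubin--Tate theory of the Honda formal group over $S$. Its homotopy is $W(S)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with $|u|=2$, and we put $I_m=(p,u_1,\dots,u_{m-1})$. If $B$ is a $K(n)$-local even periodic commutative ring, the space of ring maps $E_n(S)\to B$ is discrete. Its points are the maps $S\to\pi_0B/I_n$ together with an isomorphism of formal groups over the target \cite[Thm.~5.0.2]{Ell}. The group $\G_n$ acts on $E_n(S)$ when $S$ is an $\F_{p^n}$-algebra. A ring map to $E_n(S)$ lifts to $E_n(S)^{hg}$ if it is homotopic to its composite with $g$.

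We quote the following theorems, in which $h\geq2$ and $m\geq1$.
\begin{itemize}\itemsep0em
\item[(K1)] \emph{Purity} \cite{LMMT,CMNN}. A map of ring spectra which is a $T(h-1)\oplus T(h)$-equivalence induces a $T(h)$-equivalence on $K$-theory. The maps $K(A)\leftarrow K(\tau_{\geq0}A)\to\TC(\tau_{\geq0}A)$ are $T(h)$-equivalences.
\item[(K2)] \emph{Redshift} \cite{CMNN,Yuan,BSY}. For commutative $A$, we have $T(h)\otimes K(A)=0$ if and only if $T(h-1)\otimes A=0$. The latter implies $T(h)\otimes A=0$ \cite{Hahn}.
\item[(K3)] \emph{Nullstellensatz} \cite{BSY}. Every nonzero compact $T(m)$-local commutative algebra over $E_m(\overline\F_p)$ admits an algebra map to $E_m(\overline\F_p)$.
\end{itemize}

\section{The monodromy of algebraic $K$-theory}\label{sec:mono}

Here we prove Theorem \ref{thmB}. We construct maps from $K$-theory to $E_n(C)$, for a large field $C$, that are invariant under many symmetries. These symmetries act nontrivially on $C$. An invariance under Frobenius lets us discard that action.

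\subsection{Traces for rings with a circle action}

Let $Y$ be a commutative ring with a $\T$-action. Since $\THH(Y)$ is the free such ring on $Y$, there is an equivariant ring map $\THH(Y)\to Y$. As in \cite{Yuan}, we obtain a ring map
\[
\tr_Y\colon K(Y)\to\THH(Y)^{h\T}\to Y^{h\T},
\]
natural for equivariant maps. We identify $\T/C_p$ with $\T$, so that $Y^{tC_p}$ is again a ring with a $\T$-action. For connective $Y$, the ring $(Y^{tC_p})^{h\T}$ is the $p$-completion of $Y^{t\T}$ \cite[Lemma II.4.2]{NS}. Let $\Delta$ be the non-equivariant ring map
\[
\Delta\colon Y\to\THH(Y)\xrightarrow{\varphi}\THH(Y)^{tC_p}\to Y^{tC_p}.
\]

\begin{lem}\label{lem:trace}
For connective $Y$, the ring maps $\tr_{Y^{tC_p}}\circ K(\Delta)$ and $\can\circ\tr_Y$ from $K(Y)$ to $(Y^{tC_p})^{h\T}$ are homotopic.
\end{lem}

\begin{proof}
The equivariant ring maps $\THH(Y)\to\THH(Y^{tC_p})\to Y^{tC_p}$ and $\THH(Y)\to\THH(Y)^{tC_p}\to Y^{tC_p}$ both restrict to $\Delta$ on $Y$, so they agree. Take $\T$-fixed points. The maps $\varphi$ and $\can$ agree on $K(Y)$, because the trace factors through $\TC(Y)$.
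\end{proof}

\subsection{A Tate construction with algebraically closed residue field}

Fix $n\geq2$, and write $k=\F_{p^n}$, $E=E_n(k)$, $e=\tau_{\geq0}E$ and $L=L_{T(n)}$. Choose a coordinate $x\in\pi_0E^{B\T}$ for which $[p](x)$ is the formal sum of $px,u_1x^p,\dots,u_{n-1}x^{p^{n-1}}$ and $x^{p^n}$.

The $p$-th power map $\pi\colon\T\to\T$ acts on $\pi_0E^{B\T}/I_n=k[[x]]$ by $y\mapsto y^{p^n}$. By the universal property of Lubin--Tate theory, the $K(n)$-local colimit of $E^{B\T}$ along $\pi^*$ is therefore $E_n(k[[x]]_{\rm perf})$. Let $C$ be the completed algebraic closure of $k((x))$, with valuation ring $\cO$. We obtain a ring map
\[
\xi\colon E^{B\T}\to E_n(k[[x]]_{\rm perf})\to E_n(\cO).
\]
Let $\phi$ be the $E$-algebra automorphism of $E_n(\cO)$, or of $E_n(C)$, induced by $y\mapsto y^{p^n}$. Then $\phi\xi\simeq\xi\pi^*$.

Each $g\in\G_n$ acts on $E^{B\T}$, and so on $k[[x]]$. Let $\Gamma$ be the group of pairs $(g,\omega)$ in which $\omega$ is a continuous automorphism of $C$ that extends this action and fixes $\overline\F_p$. The projection $\Gamma\to\G_n$ is surjective, and $\xi$ is $\Gamma$-equivariant.

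\begin{defn}
Let $Y^{\rm per}$ be the pushout, in commutative rings with $\T$-action, of
\[
E\longleftarrow E^{B\T}\xrightarrow{\ \xi\ }E_n(\cO).
\]
Here all three actions are trivial and the left map is the counit. Put
\[
Y=\tau_{\geq0}Y^{\rm per},\qquad Y'=\tau_{\geq0}(Y^{tC_p}),\qquad B=L_{K(n-1)}Y^{tC_p}=L_{K(n-1)}Y'.
\]
\end{defn}

The group $\Gamma$ acts on all of these rings.

\begin{prop}\label{prop:Y}
\begin{enumerate}\itemsep0em
\item $Y^{tC_p}$ and $Y'$ are $T(n)$-acyclic, and $LY^{t\T}\simeq E_n(C)$.
\item $B$ is even periodic, and $\pi_0B/I_{n-1}\cong C$.
\item The maps $LY^{t\T}\leftarrow L({Y'}^{h\T})\to L({Y'}^{t\T})$ are equivalences. Let $\kappa\colon E_n(C)\to L({Y'}^{t\T})$ be the resulting equivalence.
\item There is a $\T$-equivariant ring map $\psi\colon Y\to Y'$ such that $\psi^{tC_p}$ is an equivalence and $L\psi^{t\T}\simeq\kappa\phi$.
\end{enumerate}
\end{prop}

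\begin{proof}
The ring $\Lambda=\pi_0E_n(\cO)$ is a domain, complete with respect to the nonzero element $x$. Hence $\pi_*Y=\Lambda/x\,[u]$ and $(Y^{\rm per})^{h\T}\simeq E_n(\cO)$. The map $Y^{h\T}\to E_n(\cO)$ is an isomorphism on homotopy in nonnegative degrees. Let $t\in\pi_{-2}Y^{h\T}$ be the orientation class, so that $ut=x$. Since $Y$ is even and connective,
\[
\pi_*Y^{t\T}=\Lambda[t^{\pm1}],\qquad\pi_*Y^{tC_p}=\Lambda[t^{\pm1}]/[p](t).
\]
Inverting $u$ on an $e$-module is a $T(i)$-equivalence for all $i\geq1$. It turns these two rings into $E_n(\cO)[1/x]$ and $E_n(\cO)[1/x]/[p](x)$. Modulo $I_n$ we have $[p](x)=x^{p^n}$, and (1) follows.

For (2), put $z=u_{n-1}$, so that $\Lambda/I_{n-1}=\cO[[z]]$. In this domain $[p](x)=x^{p^{n-1}}f$, where $f=z\epsilon+x^m$ with $\epsilon$ a unit and $m=p^n-p^{n-1}\geq2$. The constant term of $x\in\cO[[z]]$ is a nonzero element of the maximal ideal of $\cO$. So the same is true of the constant term of $f$, while the linear coefficient of $f$ is a unit. By Weierstrass preparation, $\cO[[z]]/f\cong\cO$, with $z$ mapping to a nonzero element of the maximal ideal. As $x^m=-z\epsilon$ in this quotient, inverting $x$ gives $C$ and also inverts $z$. Thus the Koszul quotient of $Y^{tC_p}[u^{-1}]$ by $I_{n-1}$ has homotopy $C[u^{\pm1}]$. It is also the Koszul quotient of $B$, which proves (2).

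In (3), the first map comes from a map whose fiber is bounded above. The second comes from a map with the $T(n)$-acyclic fiber $\Sigma Y'_{h\T}$.

For (4), the triple $({\rm id},\pi^*,\phi)$ is a map to the diagram defining $Y^{\rm per}$ from its restriction along $\pi$. It gives an equivariant map $\pi^*Y\to Y$. The adjoint $Y\to Y^{hC_p}\to Y^{tC_p}$ factors through a map $\psi\colon Y\to Y'$. The ring $Y'$ is even and connective, so
\[
\tau_{\geq0}{Y'}^{t\T}=\tau_{\geq0}{Y'}^{h\T}=\tau_{\geq0}Y^{t\T}=\tau_{\geq0}E_n(\cO).
\]
Under these identifications $\tau_{\geq0}\psi^{h\T}$ is $\phi$, by construction. Hence $\psi^{t\T}$ is an isomorphism on $\pi_0$. Its source is $2$-periodic and both sides are even, so it is an equivalence. Reducing modulo $[p](t)$ shows that $\psi^{tC_p}$ is an equivalence too. Finally, $L\psi^{t\T}$ and $\kappa\phi$ agree on $E_n(\cO)$, and so they agree on its localization $E_n(C)$.
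\end{proof}

\subsection{The open image theorem}\label{sec:open}

Let $\widetilde\G=\G_{n-1}\rtimes\widehat\Z$ be the automorphism group of $E_{n-1}(\overline\F_p)$. For an open normal subgroup $U$, let $A_U=E_{n-1}(\overline\F_p)^{hU}$. This is a $\widetilde\G/U$-Galois extension of the $K(n-1)$-local sphere, and $E_{n-1}(\overline\F_p)$ is the localized colimit of the $A_U$ \cite{DH,Rog}.

Let $S_U$ be the set of homotopy classes of ring maps $A_U\to B$. By Proposition \ref{prop:Y}(2) there is a ring map $E_{n-1}(\overline\F_p)\to B$; we fix one. It splits the Galois extension $L_{K(n-1)}(A_U\otimes B)$ of $B$. Since $B$ has no nontrivial idempotents, $S_U$ is a pointed $\widetilde\G/U$-torsor. The action of $\Gamma$ on $B$ therefore defines compatible homomorphisms
\[
\rho_U\colon\Gamma\to\widetilde\G/U,
\]
and $\ker\rho_U$ acts trivially on $S_U$.

\begin{prop}\label{prop:inv}
If $(g,\omega)\in\ker\rho_U$, there is a map of commutative rings $K(A_U)\to E_n(C)^{hg}$.
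\end{prop}

\begin{proof}
By (T2) and Proposition \ref{prop:Y}(1), the map $Y^{tC_p}\to B$ is a $T(n-1)\oplus T(n)$-equivalence. Using (K1), we associate to each $\alpha\in S_U$ the ring map
\[
\theta_\alpha\colon K(A_U)\to LK(B)\simeq LK(Y^{tC_p})\xrightarrow{\ \tr\ }LY^{t\T}=E_n(C).
\]
By naturality, $(g,\omega)\theta_\alpha\simeq\theta_{(g,\omega)\alpha}=\theta_\alpha$.

Let $\delta\colon B\to B$ be the $K(n-1)$-localization of $(\psi^{tC_p})^{-1}\circ\Delta\colon Y'\to Y^{tC_p}$. Apply Lemma \ref{lem:trace} to $Y'$, then the naturality of the trace for $\psi^{tC_p}$, and then Proposition \ref{prop:Y}(4). This gives
\[
\kappa\,\theta_\alpha\simeq L\psi^{t\T}\circ\theta_{\delta\alpha}\simeq\kappa\,\phi\,\theta_{\delta\alpha}.
\]
The map $\delta$ acts on $S_U$ as an endomorphism of a finite torsor, so some power $\delta^s$ acts trivially. Hence $\theta_\alpha\simeq\phi^s\theta_\alpha$, and $\theta_\alpha$ lifts to $E_n(C)^{h\phi^s}$.

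The inclusion $\iota\colon E_n(\F_{p^{ns}})\to E_n(C)$ identifies its source with $E_n(C)^{h\phi^s}$. Indeed, this can be checked modulo $I_n$, where it says that $y\mapsto y^{p^{ns}}-y$ is surjective on $C$ with kernel $\F_{p^{ns}}$. So $\theta_\alpha$ factors through $\iota$. As $\omega$ fixes $\overline\F_p$, we have $g\iota\simeq(g,\omega)\iota$. Therefore $g\theta_\alpha\simeq(g,\omega)\theta_\alpha\simeq\theta_\alpha$.
\end{proof}

It remains to see that the kernels of the $\rho_U$ are large. The reason is that $\G_n$ has larger dimension than $\G_{n-1}$.

\begin{lem}\label{lem:dim}
Let $H_U$ be the image of $\ker\rho_U$ in $\G_n$. Then $H_\infty=\bigcap_UH_U$ contains an open subgroup of the group of elements of reduced norm one.
\end{lem}

\begin{proof}
We use the theory of compact $p$-adic analytic groups \cite{DDMS}. Each $H_U$ is normal of finite index in $\G_n$, hence open \cite[Thm.~1.17]{DDMS}. So $H_\infty$ is closed and normal.

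The group $\widetilde\G$ has an open normal subgroup $U_1$ which is the product of a procyclic group and a uniform pro-$p$ group of dimension $(n-1)^2$. Every finite continuous subquotient of $U_1$ is generated by $(n-1)^2+1$ elements \cite[Thm.~3.8]{DDMS}. Choose a uniform open subgroup $N$ of $H_{U_1}/H_\infty$, and let $d$ be its dimension. By compactness, $H_U/H_\infty\subset N^p$ for some $U\subset U_1$. Then $N/N^p\cong(\Z/p)^d$ is a subquotient of $H_{U_1}/H_U$. The latter is a quotient of $\ker\rho_{U_1}/\ker\rho_U$, which embeds in $U_1/U$. Thus $d\leq(n-1)^2+1$, and
\[
\dim H_\infty=n^2-d\geq2n-2\geq2.
\]
The Lie algebra of $\G_n$ is the product of $\Q_p$ and the simple Lie algebra of elements of reduced trace zero in a division algebra. An ideal of dimension at least two contains the simple factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $H$ be the subgroup given by Lemma \ref{lem:dim}, and let $A$ be nonzero and compact. A ring spectrum is $T(n-1)$-acyclic if and only if it is $K(n-1)$-acyclic \cite[Lemma 2.3]{LMMT}. So $L_{T(n-1)}(A\otimes E_{n-1}(\overline\F_p))$ is a nonzero compact algebra, and (K3) gives a map $A\to E_{n-1}(\overline\F_p)$. By compactness it factors through some $A_U$. Now apply Proposition \ref{prop:inv}.
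\end{proof}

\section{Twisted topological Hochschild homology}\label{sec:thh}

In this section $n\geq1$, and $k$ is any perfect field containing $\F_{p^n}$. We write $E=E_n(k)$ and $e=\tau_{\geq0}E$. The ring $V$ has type $n+1$, and $T=T(n+1)=V[v^{-1}]$. Our aim is to construct algebras over the $K$-theory of $E^{hg}$ in which $v$-towers can be followed indefinitely.

\subsection{Construction}

For a commutative $e\otimes e$-algebra $M$ and $i\geq0$, put
\[
X_i(M)=\THH(e;M^{\otimes_ep^i})=M^{\otimes S}\otimes_{(e\otimes e)^{\otimes S}}e^{\otimes S},\qquad S=\Z/p^i.
\]
Here the copy of $e\otimes e$ indexed by $s$ maps to the copies of $e$ indexed by $s$ and $s+1$. This is a commutative ring with an action of $C_{p^i}$. The Tate diagonal induces $C_{p^i}$-equivariant ring maps $\varphi\colon X_i(M)\to X_{i+1}(M)^{tC_p}$. These are the Frobenius maps of \cite{KMN}, which are defined for arbitrary bimodules. Non-equivariantly, the $i$-th of them is the zeroth Frobenius map of the bimodule $M^{\otimes_ep^i}$.

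For $g\in\G_n$, let $e_g$ denote $e$ with the $e\otimes e$-algebra structure $({\rm id},g)$. Consider the local system of commutative rings on $\R/\Z$ with fiber $e$ and monodromy $g$. Then $X_i(e_g)$ is the colimit of its pullback to $\R/p^i\Z$, with $C_{p^i}$ acting by deck transformations. The limit of its pullback to $\R/p^j\Z$ is $e^{hg^{p^j}}$. For $j\leq i$, the counit therefore gives a $C_{p^i}$-equivariant ring map
\begin{equation}\label{eq:toX}
\THH(e^{hg^{p^j}})\to X_i(e_g).
\end{equation}
On the source, $C_{p^i}$ acts both by rotation and through the residual action of its quotient $C_{p^j}$ on $e^{hg^{p^j}}$.

It is convenient to complete these rings. As an $e$-module, $k$ is the Koszul quotient of $e$ by the sequence $p,u_1,\dots,u_{n-1},u$. We call an $e$-module \emph{complete} if it is derived complete with respect to this sequence. Let $e_r$ be the $r$-th partial totalization of $k^{\otimes_e\bullet+1}$. It is a connective commutative $e$-algebra with a compatible action of $\G_n$, and as a module it is a finite extension of shifts of $k$. The tower $\{k\otimes_ee_r\}$ is pro-constant with value $k$. Hence, for any $e$-module $N$ and $m\geq1$,
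\begin{equation}\label{eq:complete}
\lim_rN\otimes_ee_r^{\otimes_em}\ \text{ is the completion of }N.
\end{equation}

\begin{defn}
Put $M_r(g)=e_r\otimes_ee_g$ and $\Xhat_i(g)=\lim_rX_i(M_r(g))$.
\end{defn}

Tate constructions for finite groups commute with limits of towers that are uniformly bounded below. So we have Frobenius maps $\varphi\colon\Xhat_i(g)\to\Xhat_{i+1}(g)^{tC_p}$.

\begin{lem}\label{lem:approx}
\begin{enumerate}\itemsep0em
\item For all $g$ and $r$ there is an $s\geq1$ such that $M_r(g^s)\simeq M_r(1)$ as commutative $e\otimes e$-algebras.
\item The map $\THH(e)=X_i(e)\to\Xhat_i(1)$ is an equivalence modulo $p$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) it suffices to show that $g$ acts on the ring $e_r$ with finite order up to homotopy. This action is obtained from the case $k=\F_{p^n}$ by base change of spherical Witt vectors, so assume $k=\F_{p^n}$. Then $e_r$ has finitely many nonzero homotopy groups, all finite. It is thus almost of finite presentation, and its cotangent complex is almost perfect \cite[7.2.4.31, 7.4.3.18]{HA}. Obstruction theory along the Postnikov tower shows that $e_r$ has only finitely many homotopy classes of endomorphisms over the spherical Witt vectors.

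For (2), by \eqref{eq:complete} we must show that $\THH(e)/p$ is complete. It is $u$-complete because it is connective. Let $\bar e=e/(p,u)=k[[u_1,\dots,u_{n-1}]]$. Then $\THH(e)\otimes_e\bar e=\THH(\bar e;\bar e\otimes_e\bar e)$ is a finite extension of shifts of $\THH(\bar e)$. Since $\bar e$ is Noetherian and $F$-finite, the homotopy groups of $\THH(\bar e)$ are finitely generated $\bar e$-modules \cite{DM}. They are therefore complete.
\end{proof}

\subsection{A uniform Segal conjecture}

\begin{prop}\label{prop:segal}
For every finite $p$-local spectrum $F$ of type at least $n+1$ there is an integer $b$ such that, for all $g$ and $i$, the fiber of
\[
\varphi\colon F\otimes\Xhat_i(g)\to F\otimes\Xhat_{i+1}(g)^{tC_p}
\]
is $b$-truncated.
\end{prop}

\begin{proof}
For a bimodule $M$ over a ring spectrum $A$, let $\cF(A;M)$ be the fiber of $\THH(A;M)\to\THH(A;M^{\otimes_Ap})^{tC_p}$. It is exact in $M$, since the cross terms of the $p$-th tensor power are induced from the trivial group.

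We first bound $\cF(e;k)$. Cyclic invariance \cite[Thm.~E]{KMN} gives $\cF(e;k)\simeq\cF(k;k\otimes_ek)$. Indeed, both Frobenius maps are induced by the Tate diagonal on the cyclic bar construction with two vertices, labelled $e$ and $k$, and two edges labelled $k$. The bimodule $k\otimes_ek$ is a finite extension of shifts of $k$. Also $\cF(k;k)$ is bounded above, since $\THH(k)\to\THH(k)^{tC_p}$ inverts the B\"okstedt class \cite[IV.4]{NS}. So $\cF(e;k)$ is $b_0$-truncated for some $b_0$.

Now put $\gamma=g^{p^i}$. The exact functor $Q\mapsto\cF(e;Q\otimes_ee_\gamma)$ on perfect $e$-modules has the form $Q\mapsto N\otimes_eQ$ for an $e$-module $N$. We have $M_r(g)^{\otimes_ep^i}\simeq e_r^{\otimes_ep^i}\otimes_ee_\gamma$. By \eqref{eq:complete}, the fiber of $\varphi$ on $\Xhat_i(g)$ is thus the completion $\hat N$. Since $\gamma$ acts trivially on $k$,
\[
\hat N\otimes_ek\simeq\cF(e;k\otimes_ee_\gamma)\simeq\cF(e;k).
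\]
Suppose a module is complete with respect to an element $z$ of degree zero and its quotient by $z$ is $b_0$-truncated. Then its quotients by all powers of $z$ are $b_0$-truncated, and so is the module itself. Applying this to $u_{n-1},\dots,u_1$ in turn shows that $\hat N/(p,u)$ is $b_0$-truncated.

Finally, $p$ and $u$ act nilpotently on the perfect module $F\otimes e$. So $F\otimes e$ lies in the thick subcategory generated by $e/(p,u)$. This bounds $F\otimes\hat N$ independently of $g$ and $i$.
\end{proof}

\subsection{Canonical vanishing}

The last step of the preceding proof also shows that $V\otimes e$ is bounded above. The next result uses only a property of this kind.

\begin{prop}\label{prop:canvan}
Let $R$ be a connective commutative ring with $\pi_0R=\Z_p$ such that $V\otimes R$ is bounded above, and put $Z=\THH(R)^{tC_p}$. For every finite $p$-local spectrum $F$ of type at least $n+2$, the $\T$-spectrum $F\otimes Z$ is $d_0$-nilpotent for some $d_0$.
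\end{prop}

Let $\cA$ be the mod $p$ Steenrod algebra and $\cA(N)$ its usual finite sub-Hopf algebra, which contains $Q_0,\dots,Q_N$ and is centralized by $Q_{N+1}$. Homology is taken with $\F_p$-coefficients.

\begin{lem}\label{lem:lift}
There is an $N$ with the following property. Let $\cE$ be a finite $p$-local spectrum whose cohomology is free over $\cA(N)$, and let $\bar\epsilon\in H_*\cE$ be $\cA(N)$-invariant. Then $\bar\epsilon\otimes1\in\pi_*(\cE\otimes V\otimes\F_p)$ lifts to $\pi_*(\cE\otimes V\otimes R)$.
\end{lem}

\begin{proof}
Choose $m\geq0$ so that $V\otimes R$ and $V\otimes\F_p$ are $m$-truncated, and let $S=\tau_{\leq m}\Sph_{(p)}$. The units of both rings extend uniquely over $S$. It therefore suffices to lift $\bar\epsilon$ to $\pi_*(\cE\otimes S)$.

Since $\cA$ is coherent, $H^*S$ is finitely presented. So for large $N$, the map $\cA\to H^*S$ given by the generator of $H^0S$ is induced from a map $\cA(N)\to M$ of finite $\cA(N)$-modules. Then $H^*(\cE\otimes S)\cong\cA\otimes_{\cA(N)}(H^*\cE\otimes M)$ is free over $\cA$. Hence $\cE\otimes S$ is a generalized Eilenberg--MacLane spectrum \cite{Mar}, and
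\[
\pi_*(\cE\otimes S)=\Hom_{\cA(N)}(H^*\cE\otimes M,\F_p).
\]
Let $M_0\subset M$ be the image of $\cA(N)$; it has $\F_p$ as a quotient. The class $\bar\epsilon$ defines an $\cA(N)$-linear map $H^*\cE\otimes M_0\to H^*\cE\to\F_p$. Its source is free, hence injective, and so is a summand of $H^*\cE\otimes M$. Any extension of the map is the required lift.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:canvan}]
\emph{Reduction to one $F$.} Let $\Theta=\colim_d(S^{d\lambda}\otimes Z)^{h\T}$. Considering the unit of $\End(F)\otimes Z$, we see that $F\otimes Z$ is $d_0$-nilpotent for some $d_0$ if and only if $F\otimes\Theta=0$. Now $\Theta$ is a $K(R)$-module, so (K2) shows that it is $T(i)$-acyclic for $i\geq n+2$. For such $i$, if $\Theta$ is killed by the finite spectra of type $i+1$, then it is killed by those of type $i$. By the thick subcategory theorem, it suffices to find one nonzero finite $F$, of any type, for which $F\otimes Z$ is $1$-nilpotent.

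\emph{The circle action on $\THH(\F_p)$.} For a $\T$-spectrum $X$, let $\sigma\colon\Sigma X\to X^{h\T}\to X$ be the transfer followed by the forgetful map. On $\THH(\F_p)$ this is Connes' operator. Write $\THH(\F_p)=\bigoplus_t\Sigma^{2t}\F_p\cdot\mu^t$. The components of $\sigma\colon\Sigma\F_p\to\THH(\F_p)$ are Steenrod operations of odd degree. They are primitive because $\sigma$ is a derivation. Hence
\[
\sigma=\sum_{i\geq0}c_i\,\mu^{p^i}Q_i,\qquad c_i\in\F_p.
\]
Every $c_i$ is nonzero, by B\"okstedt's relation $\sigma\bar\tau_i=(\sigma\bar\tau_0)^{p^i}$ in $H_*\THH(\F_p)$; for $p=2$, read $\bar\xi_{i+1}$ for $\bar\tau_i$ \cite[\S5]{AnR}.

\emph{Choice of $F$.} Take $N$ as in Lemma \ref{lem:lift}. Let $F_1$ be a nonzero finite $p$-local spectrum with cohomology free over $\cA(N+1)$ \cite{Mit}. Put $\cE=\End(F_1)$ and $F=F_1\otimes V_0$. The module $H_*\cE$ is free over the tensor product of $\cA(N)$ and the exterior algebra on $Q_{N+1}$. Its $\cA(N)$-invariants are therefore free over that exterior algebra. So the unit is $Q_{N+1}\bar\epsilon$ for some $\cA(N)$-invariant class $\bar\epsilon$.

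For $i\leq N$ we have $Q_i\bar\epsilon=0$. For $i>N+1$, the class $Q_i\bar\epsilon$ has negative degree, and the elements of negative degree in $H_*\cE=\End(H_*F_1)$ form a nilpotent subalgebra. It follows that $\sigma\bar\epsilon$ is a unit in $H_*\cE[\mu^{\pm1}]$.

Lift $\bar\epsilon\otimes1$ to $\epsilon\in\pi_*(\End(F)\otimes R)$. Map $\epsilon$ to $\THH(R)$, apply the transfer, and then apply $\varphi$. The result is a class
\[
w\in\pi_*(\End(F)\otimes Z)^{h\T},
\]
and $aw=0$ because $w$ is a transfer. We regard $w$ as an equivariant $Z$-linear self-map of $F\otimes Z$, and we finish by showing that it is an equivalence.

Its cofiber $P$ is a perfect $Z$-module. Since $\varphi(\mu)$ is a unit, $P$ vanishes after base change to $\THH(\F_p)^{tC_p}$, and hence to $\F_p^{tC_p}=\Z_p^{tC_p}/p$. As $p=0$ in $\pi_*\Z_p^{tC_p}$, it also vanishes after base change to $\Z_p^{tC_p}$. Now $Z=\lim_t(\tau_{\leq t}\THH(R))^{tC_p}$, and the layers of this tower are $\Z_p^{tC_p}$-modules. Since $P$ is perfect, $P\otimes_Z-$ commutes with the limit, and so $P=0$.
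\end{proof}

\subsection{Following a $v$-tower}

Fix $g\in\G_n$. Let $P$ be a $C_{p^j}$-spectrum whose underlying spectrum is finite, and let $w\in\pi_q(P\otimes V)^{hC_{p^j}}$. For $i\geq j$ and $s\geq1$, inflation along $C_{p^i}\to C_{p^j}$ and the unit map carry $w$ to a class
\[
w_i\in\pi_q(P\otimes V\otimes\Xhat_i(g^s))^{hC_{p^i}}.
\]

\begin{prop}\label{prop:tower}
There is a constant $c$, independent of $s$, $i$, $j$ and $P$, with the following property. If $P$ has cells in dimensions at most $m$, if $q>m+c$, and if $w_i\neq0$, then $(vw)_{i+1}\neq0$.
\end{prop}

\begin{proof}
Write $\Xhat_i=\Xhat_i(g^s)$. Let $b$ be a bound in Proposition \ref{prop:segal} for both $V$ and $V/v$. Let $R$ be the pullback of $\tau_{\geq0}(e^{hg})\to\pi_0(e^{hg})\leftarrow\Z_p$. It satisfies the hypotheses of Proposition \ref{prop:canvan}, which provides an exponent $d_0$ for $F=V/v$. The ring $R$ maps to $e^{hg^s}$ for every $s$. So by \eqref{eq:toX}, each $\Xhat_{i+2}^{tC_p}$ is an equivariant module over $\THH(R)^{tC_p}$. Therefore $V/v\otimes\Xhat_{i+2}^{tC_p}$ is a $d_0$-nilpotent $C_{p^{i+1}}$-spectrum. We take $c=b+2d_0$.

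Suppose that $(vw)_{i+1}=0$. Then $w_{i+1}$ is the boundary of a class
\[
y\in\pi_{q+|v|+1}(P\otimes V/v\otimes\Xhat_{i+1})^{hC_{p^{i+1}}}.
\]
Let $a$ be the Euler class for $C_{p^{i+1}}$. Nilpotence gives $\varphi(a^{d_0}y)=0$. The fiber of $\varphi$ on $S^{d_0\lambda}\otimes P\otimes V/v\otimes\Xhat_{i+1}$ is $(m+c)$-truncated, and so are its homotopy fixed points. Hence $a^{d_0}y=0$.

The class $a$ becomes invertible after applying $(-)^{tC_p}$. So $y$, and with it $w_{i+1}$, is killed by the canonical map induced by $\Xhat_{i+1}^{hC_p}\to\Xhat_{i+1}^{tC_p}$. But $\varphi$ and the canonical map are both unital, so $\varphi(w_i)=\can(w_{i+1})=0$. As $q>m+b$, Proposition \ref{prop:segal} forces $w_i=0$.
\end{proof}

We need a class with which to start the tower. Let $S(j\lambda)$ be the unit sphere in $j\lambda$, and put
\[
P_{d,j}=S^{d\lambda}\otimes D(S(j\lambda)_+),
\]
where $D$ is the Spanier--Whitehead dual. This is a finite free $C_{p^j}$-spectrum, and its underlying spectrum has cells in dimensions at most $2d$.

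\begin{prop}\label{prop:detect}
For all $d,N\geq0$ there are $j$ and $s$ such that the class
\[
w=v^Na^d\in\pi_{N|v|}(P_{d,j}\otimes V)^{hC_{p^j}}
\]
has $w_j\neq0$.
\end{prop}

\begin{proof}
By (K1) and (K2), $T\otimes\TC(e)\neq0$. Hence $T\otimes\THH(e)^{h\T}\neq0$, and $v$ is not nilpotent in $(V\otimes\THH(e))^{h\T}$. The cofiber of $a$ on these fixed points is a shift of $V\otimes\THH(e)$, on which $v$ is nilpotent. So $a$ becomes invertible once $v$ is inverted. Thus $w=v^Na^d$ is not nilpotent in the graded ring spectrum $\{(S^{d\lambda}\otimes V\otimes\THH(e))^{h\T}\}_d$.

For a tower of ring spectra, the kernel of $\pi_*\lim\to\lim\pi_*$ is a square-zero ideal. We use this twice. First, $V\otimes\THH(e)$ is $p$-complete, so
\[
(S^{d\lambda}\otimes V\otimes\THH(e))^{h\T}\simeq\lim_j\,(P_{d,j}\otimes V\otimes\THH(e))^{hC_{p^j}}.
\]
Since $w^4\neq0$, we have $w^2\neq0$ at some stage $j$. Second, $V\otimes\THH(e)\simeq\lim_rV\otimes X_j(M_r(1))$ by Lemma \ref{lem:approx}(2). So $w$ is nonzero in $(P_{d,j}\otimes V\otimes X_j(M_r(1)))^{hC_{p^j}}$ for some $r$.

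Choose $s$ as in Lemma \ref{lem:approx}(1). We obtain an equivariant ring map
\[
\Xhat_j(g^s)\to X_j(M_r(g^s))\simeq X_j(M_r(1)),
\]
and therefore $w_j\neq0$.
\end{proof}

\section{Failure of the telescope conjecture}\label{sec:fail}

We keep the notation of Sec.~\ref{sec:thh}. That section produced large powers of Euler classes which are not $v$-torsion. We now show that the telescope conjecture would forbid them.

\subsection{Fixed points of Lubin--Tate theory}

\begin{thm}\label{thm:fixed}
Let $n\geq1$, let $k\supset\F_{p^n}$ be a perfect field, and let $g\in\G_n$ have infinite order. Then $K(E_n(k)^{hg})$ does not satisfy the telescope conjecture at height $n+1$.
\end{thm}

By Lemma \ref{lem:perm} we may replace $g$ by a power, and so assume that it topologically generates a copy of $\Z_p$. For $s\geq1$ and $j\geq0$, put
\[
\gamma=g^s,\qquad G=C_{p^j},\qquad A_{s,j}=\tau_{\geq0}E^{h\gamma^{p^j}}=\tau_{\geq0}e^{h\gamma^{p^j}}.
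\]
A generator of $G$ acts on $A_{s,j}$ through $\gamma$. We prepare for the proof with three lemmas.

\begin{lem}\label{lem:traceone}
Let $\beta=\tau_{\geq0}L_{K(n)}(A_{s,j}\otimes MU)$. The trace map of the $G$-action on $\pi_0\beta$ takes the value $1$.
\end{lem}

\begin{proof}
Let $E'=E_n(\F_{p^n})$. The ring $\pi_0L_{K(n)}(E'\otimes E')$ consists of the continuous $\pi_0E'$-valued functions on the extended stabilizer group, and $\gamma$ acts on the first factor by translation \cite{DH}. The quotient of that group by the closure of $\langle\gamma^{p^j}\rangle$ is a profinite set with a free $G$-action. Let $\chi$ be the characteristic function of a clopen fundamental domain. It is fixed by $\gamma^{p^j}$, and $\sum_{0\leq t<p^j}\gamma^t\chi=1$.

By the splitting of $L_{K(n)}BP$ in \cite[Thm.~4.1]{HoSa}, the spectrum $L_{K(n)}MU$ is a retract of an $E'$-module. Its unit therefore extends to a map of spectra $E'\to L_{K(n)}MU$. Apply this map to the second factor, and $E'\to E$ to the first. This carries $\chi$ to an element of $\pi_0L_{K(n)}(E\otimes MU)$ with the same two properties. As $L_{K(n)}(E\otimes MU)$ is even, the $\gamma^{p^j}$-invariants of this group are $\pi_0\beta$.
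\end{proof}

\begin{lem}\label{lem:MU1}
The $G$-spectrum $L_{T(n+1)}K(A_{s,j}\otimes MU)$ is $1$-nilpotent.
\end{lem}

\begin{proof}
The maps $A_{s,j}\otimes MU\to L_{K(n)}(A_{s,j}\otimes MU)\leftarrow\beta$ are $T(n)$-equivalences, by (T2), and all three rings are $T(n+1)$-acyclic. By (K1), it suffices to show that the $p$-completion $Y$ of $\TC(\beta)$ is $1$-nilpotent. We use a connectivity argument in the style of \cite{CM}.

By Lemma \ref{lem:traceone}, the $G$-Tate construction vanishes on every equivariant module spectrum over the discrete ring $\pi_0\beta$. This vanishing is preserved by extensions and by limits of uniformly bounded below towers. Using the Postnikov tower of $\THH(\beta)$, we obtain it for $\THH(\beta)_{hC_{p^i}}$. These spectra are the layers of the tower defining $\TR(\beta)$, so we obtain it for $\TR(\beta)$ and then for $Y$.

Hence $(S^\lambda\otimes Y)^{hG}\simeq(S^\lambda\otimes Y)_{hG}$. Since $Y$ is $(-1)$-connective, this spectrum has trivial $\pi_0$, and so $a\cdot1=0$.
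\end{proof}

\begin{lem}\label{lem:uniform}
Suppose that $K(E^{hg})$ satisfies the telescope conjecture at height $n+1$. Then there is a $d$ such that $T\otimes K(A_{s,j})$ is a $d$-nilpotent $C_{p^j}$-spectrum for all $s$ and $j$.
\end{lem}

\begin{proof}
Write $A=A_{s,j}$, and give $MU$ the trivial cyclotomic structure. The map
\[
MU\otimes\TC(A)\to\TC(\THH(A)\otimes MU)
\]
is a $p$-adic equivalence. Indeed, this holds for the finite skeleta of $MU$, and $p$-adic $\TC$ lowers connectivity by at most one. The target is $p$-adically the fiber of a $G$-map
\[
(\THH(A)\otimes MU)^{h\T}\to(\THH(A)\otimes MU)^{t\T}.
\]
The $\T$-equivariant ring map $\THH(MU)\to MU$ makes each of these two spectra a $G$-equivariant module over $K(A\otimes MU)$. By Lemma \ref{lem:MU1}, each is $1$-nilpotent after smashing with $T$. Therefore $MU\otimes T\otimes\TC(A)$ is $2$-nilpotent.

By (T1), it follows that $L_{n+1}\Sph\otimes T\otimes\TC(A)$ is $d$-nilpotent for some $d$ depending only on $n$ and $p$. The hypothesis, together with Lemma \ref{lem:perm} and (K1), identifies this $G$-spectrum with $T\otimes K(A)$.
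\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Suppose that the conjecture holds. Take $d$ from Lemma \ref{lem:uniform} and $c$ from Proposition \ref{prop:tower}, and choose $N$ with $N|v|>2d+c$. Proposition \ref{prop:detect} gives $j$ and $s$ such that $w=v^Na^d$ has $w_j\neq0$. By Proposition \ref{prop:tower} and induction,
\[
(v^tw)_{j+t}\neq0\qquad\text{for all }t\geq0.
\]

On the other hand, Lemma \ref{lem:uniform} shows that $w$ maps to zero in
\[
(P_{d,j}\otimes T\otimes K(A_{s,j}))^{hG}\simeq(P_{d,j}\otimes V\otimes K(A_{s,j}))^{hG}[v^{-1}].
\]
This equivalence holds because $P_{d,j}$ is a finite free $G$-spectrum. So $v^tw$ vanishes in $(P_{d,j}\otimes V\otimes K(A_{s,j}))^{hG}$ for some $t$. The trace map and \eqref{eq:toX} give a $C_{p^{j+t}}$-equivariant ring map
\[
K(A_{s,j})\to\THH(A_{s,j})\to\Xhat_{j+t}(g^s),
\]
where the group acts on $K(A_{s,j})$ through $G$. Hence $(v^tw)_{j+t}=0$, a contradiction.
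\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec:proofA}

Conditions (2) and (3) are equivalent by two applications of (K2), and (2) implies (1). It remains to show that (1) fails when (3) fails. Put $n=h-1\geq2$, and suppose that $R'=L_{T(n-1)}R$ is nonzero and that $K(K(R))$ satisfies the telescope conjecture at height $n+1$. By Lemma \ref{lem:perm}, so does $K(K(R'))$.

The category of $T(n-1)$-local commutative rings is compactly generated. So $R'$ is a filtered colimit in this category of compact objects $R_\alpha$, which are necessarily nonzero. Let $R''$ be their colimit in the category of all commutative rings. Then $R''\to R'$ is a $T(n-1)$-equivalence between $T(n)$-acyclic rings. By (K1) and (K2), $K(R'')\to K(R')$ is a $T(n)$-equivalence between $T(n+1)$-acyclic rings. Applying (K1) again, we find that
\[
K(K(R''))=\colim_\alpha K(K(R_\alpha))
\]
satisfies the telescope conjecture at height $n+1$.

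The group $H$ of Theorem \ref{thmB} has dimension $n^2-1>0$, so it contains an element $g$ of infinite order. That theorem gives a ring map $K(K(R_\alpha))\to K(E_n(C)^{hg})$ for every $\alpha$. By Lemma \ref{lem:perm}, $K(E_n(C)^{hg})$ satisfies the conjecture at height $n+1$. This contradicts Theorem \ref{thm:fixed}. \qed

\subsection{The iterated $K$-theory of $ku$}

\begin{cor}\label{cor:an}
Let $n\geq3$. At every prime, $\ka_n$ fails the telescope conjecture at height $h$ if and only if $2\leq h\leq n$. In particular, the fiber of $(\ka_n)_{(p)}\to L_n\ka_n$ is not bounded above.
\end{cor}

\begin{proof}
By (K2) and induction, $T(i)\otimes\ka_m$ is nonzero for $1\leq i\leq m$ and zero for $i>m$. The conjecture holds for all spectra at height one. For $h\geq3$, apply Theorem \ref{thmA} to $R=\ka_{n-2}$.

For $h=2$, choose a prime $\ell\neq p$. The traces $K(A)\to\THH(A)\to A$ and Quillen's computation of $K(\overline\F_\ell)$ give maps of commutative rings
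\[
\ka_{n-1}\to K(ku)\to K(\F_\ell)\to E_1(\F_p)^{h\psi^\ell},
\]
where $\psi^\ell\in\G_1$ is the Adams operation. Apply $K$ to the composite, and use Theorem \ref{thm:fixed} and Lemma \ref{lem:perm}.

For the last statement, a fiber that is bounded above is $T(n)$-acyclic. It would force $T(n)\otimes\ka_n$ to be $L_n$-local.
\end{proof}

\begin{rem}
Theorem \ref{thmA} does not extend to $h=2$. By Suslin's theorem and (K1), the $T(2)$-localization of $K(K(\mathbb{C}))$ is that of $K(ku)$. This is nonzero. It is also $K(2)$-local, at least for $p\geq5$, by the result of \cite{HRW} for the Adams summand and Lemma \ref{lem:perm}.
\end{rem}

\section{Further questions}\label{sec:q}

We end with two problems that our arguments do not settle. Corollary \ref{cor:an} rules out the Lichtenbaum--Quillen property for $\ka_n$ with respect to $L_n$, but says nothing about its telescopic form.

\begin{question}
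For $n\geq3$, is the fiber of $(\ka_n)_{(p)}\to L_n^f\ka_n$ bounded above?
\end{question}

The final section of \cite{LSW} compares $K(K(R))$ with the $K$-theory of the category ${\rm Mot}_R$ of noncommutative motives, by means of a ring map $K(K(R))\to K({\rm Mot}_R)$. By Lemma \ref{lem:perm}, a failure of the telescope conjecture for the target would be a stronger statement than Theorem \ref{thmA}.

\begin{question}
Does $K({\rm Mot}_R)$ violate the telescope conjecture at every height $h\geq3$ at which it is nontrivial?
\end{question}

\end{document}
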